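\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ve}[1]{\mathbf{#1}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\dst}[1]{\lVert #1\rVert_{\mathbb T}}
\DeclareMathOperator{\rest}{rest}

\title{Explicit Identification of Sparse Linear Operators\\ Beyond the Square-Root Bottleneck}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a linear operator with $K$ significant components on an $L\times L$ delay-Doppler grid from its noisy response to one probing signal. Known explicit probing signals guarantee efficient and robust recovery of all such operators only from about $K^2$ samples. We construct an explicit signal of length $(L+K)L^{o(1)}$ for which $KL^{o(1)}$ samples of the response suffice. This is optimal up to the factor $L^{o(1)}$. Recovery is possible by $\ell_1$-minimization, and also by a deterministic algorithm running in time $KL^{o(1)}$. Both methods work for all operators simultaneously and tolerate noise and approximate sparsity. As a special case we obtain, for every length $L$, explicit partial Fourier matrices with $KL^{o(1)}$ rows and a deterministic sparse Fourier transform with running time $KL^{o(1)}$. These yield an explicit and stable scheme for the compressive identification of continuous-time underspread systems.
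\end{abstract}

\section{Introduction}

A radar scene or a multipath channel acts on a transmitted signal as a weighted sum of delays and Doppler shifts. Suppose that $L$ delays and $L$ Doppler shifts are possible, that only $K$ of the $L^2$ weights are significant, and that we do not know which ones. How should the system be probed, and how many samples of its response are needed?

If noise and computation are disregarded, the answer is known. Building on the identifiability theory of Kailath \cite{Kai}, Bello \cite{Bel}, and Pfander and Walnut \cite{PW06}, Heckel and B\"olcskei \cite{HB} showed that $L$ samples of the response to a generic signal determine every operator with $K\le L/2$; see also \cite{PW16}. They further showed that the response can be undersampled when $K$ is smaller. Their worst-case guarantee rests on a combinatorial search, and they assess the effect of noise by simulation.

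A system designer needs more: a signal that can be written down, an efficient algorithm, and an error bound that holds for every operator. To our knowledge, these three requirements have been met together only with about $K^2$ samples. The standard example is the Alltop sequence, which is guaranteed to work for $K$ up to the order of $\sqrt L$ \cite{HS,PRT}. This limit is known as the square-root bottleneck. By the Welch bound, no argument based on coherence can pass it. Random signals work for $K$ up to the order of $L/\log^4L$ \cite{KMR}, but no efficient way of certifying a given draw is known. The same gap exists in the simpler problem of choosing rows of the discrete Fourier transform (DFT) matrix.

\paragraph*{Contributions}
We close this gap up to a subpolynomial factor. For every $L$ and $K$ we construct a probing signal and a set of $KL^{o(1)}$ sampling instants from which every operator is recovered robustly by $\ell_1$-minimization. In particular, a signal of length $N$ identifies $N^{1-o(1)}$ components among $N^{2-o(1)}$ candidates. We also give a deterministic recovery algorithm with running time $KL^{o(1)}$.

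Operators without delay are multiplications by trigonometric polynomials. Our results therefore include explicit sampling patterns and a deterministic sparse Fourier transform, both with almost linear dependence on $K$. We apply these patterns to the compressive identification problem of \cite[Sec.~7.2]{HB} in continuous time.

The construction rests on two ideas. First, an operator on $\C^L$ can be lifted to an operator on functions on a vector space $\F_q^n$ in a way that nearly preserves sparsity and loses no information. Second, over $\F_q^n$, the responses to $q$ chirps built from Hilbert-type matrices sort the components of the operator into the buckets of a lossless expander.

\paragraph*{Relation to previous work}
Explicit windows whose Gabor systems have full spark are known \cite{Mal} (see \cite{LPW} for generic windows), but they come without efficient robust recovery. Prony's method needs only $2K$ Fourier samples, but it can be exponentially unstable when frequencies cluster \cite{Moi}. Bourgain et al.\ \cite{BDFKK} pass the square-root bottleneck for the restricted isometry property, by a very small power, with a specially selected set of chirps. If arbitrary linear measurements are allowed, explicit expanders \cite{GUV} give robust recovery from $K^{1+\epsilon}$ measurements, up to logarithmic factors \cite{BGIKS}. The difficulty here is that only samples of a response are available.

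The robust deterministic sparse Fourier transforms known to us use at least of the order of $K^2$ samples \cite{Iwen,MZIC,LN}. (The guarantee in \cite{LN} is stronger than ours and requires that many.) The closest result is that of Cheraghchi and Indyk \cite{CI}, who achieve $K^{1+\epsilon}$, up to logarithmic factors, for the Walsh--Hadamard transform. They realize linear expanders by sampling on subspaces of $\F_2^n$, and we follow this idea. It does not apply directly to cyclic groups, which may have no nontrivial subgroups. Nor does it apply directly to operators, for which one probe can measure only commuting quantities.

Several further ingredients are borrowed. The expander is the multiplicity-code graph of Kalev and Ta-Shma \cite{KT}, whose proof we reproduce. That chirps project the delay-Doppler plane along lines is well known; see, e.g., \cite{Fish}. The geometric fact behind our chirps, namely that the osculating flags of a rational normal curve are isotropic, is classical \cite{Sot}. Our lifting is related to the windowed resampling of \cite{DR,HvdH}. The algorithm combines the iteration of \cite{BIR} with phase tests as in \cite{HIKP}.

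\paragraph*{Organization of the paper}
Section~\ref{sec:problem} formulates the problem and Section~\ref{sec:main} states the results. The probing signal is constructed and analyzed in Section~\ref{sec:proof}. Section~\ref{sec:alg} describes the fast algorithm. Section~\ref{sec:comp} treats Fourier sampling and continuous-time systems.

\paragraph*{Notation}
We write $e(\theta)=e^{j2\pi\theta}$, $\Z_L=\Z/L\Z$, and $\dst{\theta}$ for the distance from $\theta$ to $\Z$. For a vector $\ve v$, $\nrm{\ve v}_{(K)}$ is the sum of the $K$ largest moduli of its entries, and
\[
\sigma_K(\ve v)=\nrm{\ve v}_1-\nrm{\ve v}_{(K)}
\]
is the error of its best $K$-term approximation. We also allow the entries of a vector to lie in a Hilbert space, in which case moduli are replaced by norms. Running times count arithmetic operations, including evaluations of $e(\cdot)$ and $\arg$, at unit cost.

\section{Problem statement}\label{sec:problem}

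We consider the operators that act on sequences $c\colon\Z\to\C$ according to
\begin{equation}\label{eq:model}
(Hc)[t]=\sum_{k=0}^{L-1}\sum_{m=0}^{L-1}s_{k,m}\,c[t-k]\,e(mt/L),\qquad t\in\Z .
\end{equation}
The vector $\ve s=(s_{k,m})\in\C^{L^2}$ is the discrete spreading function of $H$. On $L$-periodic inputs, $H$ acts as an $L\times L$ matrix, and \eqref{eq:model} becomes the Gabor system of equations studied in \cite{HB,HS,PRT,KMR}.

A \emph{design} consists of a finitely supported probing signal $c$ with $|c[t]|\le1$ and a finite set $\Omega\subset\Z$ of sampling instants. The observation is
\[
\ve y=\big((Hc)[t]\big)_{t\in\Omega}+\ve w=\ve A\ve s+\ve w ,
\]
where $\ve w$ is an arbitrary noise vector.

\subsection{Robust identifiability}

We use the robust null space property \cite[Ch.~4]{FR}, in a form that also covers multiple measurement vectors.

\begin{definition}\label{def:robust}
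A matrix $\ve A$ is \emph{robust of order $K$ with constant $\tau$} if
\begin{equation}\label{eq:robust}
\nrm{\ve s}_{(K)}\le\tfrac14\nrm{\ve s}_1+\tau\nrm{\ve A\ve s}_2
\end{equation}
for all vectors $\ve s$ with entries in an arbitrary Hilbert space.
\end{definition}

If $\ve s_1$ and $\ve s_2$ are $K$-sparse, \eqref{eq:robust} gives $\nrm{\ve s_1-\ve s_2}_1\le4\tau\nrm{\ve A\ve s_1-\ve A\ve s_2}_2$. This is a quantitative form of stable identifiability in the sense of \cite{HB}. The following standard lemma shows that it comes with a convex recovery method.

\begin{lemma}\label{lem:bp}
Let $\ve A$ be robust of order $K$ with constant $\tau$, and let $\ve y=\ve A\ve s+\ve w$ with $\nrm{\ve w}_2\le\epsilon$. Every solution $\hat{\ve s}$ of
\[
(\mathrm{P1})\quad\begin{cases}\text{minimize}&\nrm{\hat{\ve s}}_1\\ \text{subject to}&\nrm{\ve A\hat{\ve s}-\ve y}_2\le\epsilon\end{cases}
\]
satisfies $\nrm{\hat{\ve s}-\ve s}_1\le4\sigma_K(\ve s)+8\tau\epsilon$.
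\end{lemma}
\begin{proof}
Let $\ve d=\hat{\ve s}-\ve s$ and let $\Gamma$ index the $K$ largest entries of $\ve s$. From $\nrm{\hat{\ve s}}_1\le\nrm{\ve s}_1$ we get $\nrm{\ve d_{\Gamma^c}}_1\le\nrm{\ve d_\Gamma}_1+2\sigma_K(\ve s)$. Since $\nrm{\ve A\ve d}_2\le2\epsilon$, it follows that
\[
\nrm{\ve d}_1\le2\nrm{\ve d}_{(K)}+2\sigma_K(\ve s)\le\tfrac12\nrm{\ve d}_1+4\tau\epsilon+2\sigma_K(\ve s).\qedhere
\]
\end{proof}

\section{Main results}\label{sec: main}\label{sec:main}

Throughout, $L$ exceeds a suitable absolute constant, and
\[
\Xi=\exp\!\big(C(\log L)^{2/3}(\log\log L)^{1/3}\big)=L^{o(1)},
\]
where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{th:design}
For every $1\le K\le L^2$ there is a design $(c,\Omega)$, computable deterministically in time $(L+K)\Xi$, with the following properties.
\begin{enumerate}
\item[i)] The signal $c$ is supported on an interval of length at most $(L+K)\Xi$, and $|\Omega|\le K\Xi$.
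\item[ii)] The matrix $\ve A$ is robust of order $K$ with constant $\Xi$.
\end{enumerate}
\end{theorem}
\begin{proof}See Section~\ref{sec:proof}.\end{proof}

Every design needs at least $K$ samples, so the size of $\Omega$ is optimal up to the factor $\Xi$. The program (P1) has $L^2$ unknowns. The next result shows that recovery can be nearly as fast as writing down the answer.

\begin{theorem}\label{th:alg}
For the design in Theorem~\ref{th:design} there is a deterministic algorithm with running time $K\Xi$ that, for every $\ve s\in\C^{L^2}$ and every $\ve w$, computes from $\ve y=\ve A\ve s+\ve w$ a $K$-sparse vector $\hat{\ve s}$ with
\begin{equation}\label{eq:alg}
\nrm{\hat{\ve s}-\ve s}_1\le2\sigma_K(\ve s)+\Xi\nrm{\ve w}_2+L^{-10}\nrm{\ve s}_1 .
\end{equation}
\end{theorem}
\begin{proof}See Section~\ref{sec:alg}.\end{proof}

For $\Omega_0\subseteq\Z_L$, let $\ve F^{\Omega_0}=\big(e(mt/L)\big)_{t\in\Omega_0,\,m\in\Z_L}$ be the corresponding partial DFT matrix.

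\begin{theorem}\label{th:dft}
For every $1\le K\le L$ there is a set $\Omega_0\subseteq\Z_L$ with $|\Omega_0|\le K\Xi$, computable deterministically in time $K\Xi$, such that $\ve F^{\Omega_0}$ is robust of order $K$ with constant $\Xi$. Moreover, for every $\ve s\in\C^L$ and every $\ve w$, a $K$-sparse vector satisfying \eqref{eq:alg} can be computed deterministically from $\ve F^{\Omega_0}\ve s+\ve w$ in time $K\Xi$.
\end{theorem}
\begin{proof}See Section~\ref{sec:comp}.\end{proof}

None of these results requires separation of the components or any arithmetic property of $L$.

\paragraph*{Limitations}
The results are asymptotic, and we make no claim for practical values of $L$. We prove \eqref{eq:robust}, not the restricted isometry property. For $K\le L$ the probing signal extends over $L^{o(1)}$ periods of the operator, so Theorems~\ref{th:design} and~\ref{th:alg} rely on the Doppler shifts lying on the grid in \eqref{eq:model}. We leave open whether a single explicit period suffices for all $L^2$ shifts. For supports inside a rectangle of area at most one it does, and no grid assumption is needed (Corollary~\ref{cor:cont}).

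\section{Proof of Theorem~\ref{th:design}}\label{sec:proof}

We fix the parameters
\[
n=\Big\lfloor\Big(\frac{\log L}{\log\log L}\Big)^{1/3}\Big\rfloor,\qquad M=\lceil L^{1/n}\rceil,\qquad J=\lceil20\log_2L\rceil,\qquad R=16JM .
\]
Let $q$ be the least prime above $4R$, so that $q\le8R$, and put
\[
\Lambda=(100J)^{2n},\qquad \eta=\Lambda^{-3},\qquad \delta=L^{-17},\qquad \omega=e(1/q).
\]
Then $L\le M^n\le2^nL$. For large $L$ we also have $q>\Lambda^4$, $\Lambda\ge8n^2$, and $q^{2n}\le L^3$. Both $\log q$ and $n\log\Lambda$ are of order $(\log L)^{2/3}(\log\log L)^{1/3}$. Every overhead factor below is at most a fixed power of $q\Lambda^n$, and hence at most $\Xi$.

\subsection{Lifting the operator to a vector space}

Let $V=\F_q^n\times\F_q^n$. For $\mu=(\ve a,\ve b)\in V$, define the time-frequency shift of a function $G$ on $\F_q^n$ by
\[
(W_\mu G)(\ve t)=\omega^{\ve b^T\ve t}\,G(\ve t-\ve a).
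\]
We connect $\F_q^n$ with $\Z_L$ through $\Z^n$, using the homomorphism
\[
\kappa\colon\Z^n\to\Z_L,\qquad\kappa(\ve t)=\sum_{i=0}^{n-1}t_iM^i .
\]
On any translate of $\{0,\dots,M-1\}^n$, the map $\kappa$ takes each value at most $2^n$ times. The box $\{-2R,\dots,2R\}^n$ is covered by $(65J)^n$ such translates. Hence
\begin{equation}\label{eq:fiber}
\big|\{\ve t\in\{-2R,\dots,2R\}^n:\kappa(\ve t)=k\}\big|\le(130J)^n\le\Lambda\qquad\text{for all }k\in\Z_L .
\end{equation}
These solutions can be listed by base-$M$ expansion. Since $q>4R$, the box embeds in $\F_q^n$, whose elements we represent by integer vectors in $(-q/2,q/2)^n$.

Let $\varphi(t)=\cos^{2J}(\pi t/(2R))$ for $|t|\le R$ and $\varphi(t)=0$ otherwise, and write $\varphi(\ve t)=\prod_i\varphi(t_i)$. For a function $G$ on $\F_q^n$ and a function $g$ on $\Z_L$, put
\begin{equation}\label{eq:PR}
(\mathcal PG)[t]=\sum_{\ve t:\,\kappa(\ve t)=t}\varphi(\ve t)G(\ve t),\qquad(\mathcal Rg)(\ve t)=\varphi(\ve t)\,g[\kappa(\ve t)].
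\end{equation}

\begin{lemma}\label{lem:lift}
There is a matrix $\Psi$ such that, for $H$ acting on $L$-periodic sequences,
\begin{equation}\label{eq:lift}
\mathcal RH\mathcal P=\sum_{\mu\in V}(\Psi\ve s)_\mu W_\mu .
\end{equation}
It splits as $\Psi=\Psi_0+\Psi_1$, with the following properties.
\begin{enumerate}
\item[i)] Each column of $\Psi_0$ has at most $\Lambda$ nonzero entries, all of modulus at most one.
\item[ii)] $\nrm{\Psi_1\ve s}_1\le\delta\nrm{\ve s}_1$ for all $\ve s$.
\item[iii)] For each $\lambda=(k,m)$ there is a row $\mu(\lambda)$ of $\Psi_0$ whose only nonzero entry lies in column $\lambda$. This entry $\psi_\lambda$ satisfies $|\psi_\lambda|\ge1/\Lambda$.
\end{enumerate}
A column of $\Psi_0$, the map $\lambda\mapsto\mu(\lambda)$, and its inverse can be evaluated in time $(q\Lambda)^{O(1)}$.
\end{lemma}

\begin{proof}
If $H$ is the single shift $(k,m)$, then
\[
(\mathcal RH\mathcal PG)(\ve t)=\sum_{\ve a:\,\kappa(\ve a)=k}\varphi(\ve t)\varphi(\ve t-\ve a)\,e\big(m\kappa(\ve t)/L\big)\,G(\ve t-\ve a),
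\]
where $\ve a$ ranges over $\{-2R,\dots,2R\}^n$. Expand the coefficient of $G(\ve t-\ve a)$ in the characters $\omega^{\ve b^T\ve t}$. This gives \eqref{eq:lift} with
\[
\Psi_{(\ve a,\ve b),(k,m)}=\prod_{i=0}^{n-1}\phi_{a_i}(\theta_i),\qquad
\theta_i=\frac{mM^i}{L}-\frac{b_i}q,\qquad
\phi_a(\theta)=\frac1q\sum_{t\in\Z}\varphi(t)\varphi(t-a)e(\theta t)
\]
for these $\ve a$, and with all other entries zero. Clearly $|\phi_a|\le1$. We claim that
\begin{align}
|\phi_a(\theta)|&\le2^{-J}&&\text{if }\dst\theta\ge1/(4M),\label{eq:tail}\\
|\phi_a(\theta)|&\ge1/(256J)&&\text{if }\dst\theta\le1/(2q)\text{ and }0\le a<M.\label{eq:peak}
\end{align}

The function $\varphi$ has $2J-1$ continuous derivatives. By Bernstein's inequality, its $i$th derivative is bounded by $(\pi J/R)^i$. The $J$th finite difference of $\varphi(t)\varphi(t-a)$ is therefore bounded by $(2\pi J/R)^J$, and it is supported on at most $q$ integers. If $\dst\theta\ge1/(4M)$, then $|1-e(\theta)|\ge1/M$. Summing by parts $J$ times gives $|\phi_a(\theta)|\le(2\pi JM/R)^J=(\pi/8)^J$, which proves \eqref{eq:tail}.

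Under the hypotheses of \eqref{eq:peak}, all nonzero terms in the sum have argument at most $\pi R/q\le\pi/4$ in modulus. Moreover, $\varphi(t)\ge1-J(\pi M/(2R))^2\ge0.99$ for $|t|\le M$. The terms with $0\le t<M$ then give $\operatorname{Re}\phi_a(\theta)\ge M/(2q)\ge1/(256J)$.

Let $\Psi_0$ consist of the entries for which $\dst{\theta_i}<1/(4M)$ for all $i$. For a given column, this leaves at most $q/(2M)+1\le65J$ values of each $b_i$. Together with \eqref{eq:fiber}, this proves i). By \eqref{eq:tail}, each column of $\Psi_1$ has $\ell_1$-norm at most $q^{2n}2^{-J}\le\delta$, which proves ii).

For iii), let $\mu(k,m)=(\ve a,\ve b)$, where $\ve a$ is the vector of base-$M$ digits of $k$, and $b_i$ is a nearest integer to $qmM^i/L$, reduced modulo $q$. By \eqref{eq:peak}, $|\psi_\lambda|\ge(256J)^{-n}\ge1/\Lambda$. In this row, the columns $(k',m')$ with $k'\ne k$ vanish because $\kappa(\ve a)=k$. For $m'\ne m$, put $\theta=\dst{(m'-m)/L}\ge M^{-n}$, and let $i\ge0$ be minimal with $\theta M^i\ge1/(2M)$. Then $i<n$ and $\theta M^i\le1/2$, so
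\[
\dst{m'M^i/L-b_i/q}\ge\frac1{2M}-\frac1{2q}\ge\frac1{4M}.
\]
The entry in column $(k,m')$ therefore does not belong to $\Psi_0$.

It remains to invert $\mu(\cdot)$. We have $k=\kappa(\ve a)$, and $b_0$ determines $m/L$ modulo one to within $1/(2q)$. The solutions of $M^i\theta\equiv b_i/q$ modulo one are $M^{-i}$ apart. Since $M+1<q$, knowing $m/L$ to within $1/(2qM^{i-1})$ singles out the solution that lies within $1/(2qM^i)$ of $m/L$. After the step $i=n-1$, the error is below $1/(2L)$, which determines $m$.
\end{proof}

\subsection{Chirps that realize an expander}

Index the coordinates of $\F_q^n$ by $0,\dots,n-1$, and consider the symmetric polynomial matrix
\[
\ve B(X)=\Big(\frac{X^{i+i'+1}}{i+i'+1}\Big)_{i,i'=0}^{n-1}.
\]
It is well defined because $q>2n$. For $\alpha\in\F_q$ and $\ve u\in\F_q^n$, define the chirp
\[
G_{\alpha,\ve u}(\ve t)=\omega^{\frac12\ve t^T\ve B(\alpha)\ve t-\ve u^T\ve t},
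\]
where the exponent is computed in $\F_q$. Write $Q_\alpha(\mu)=\frac12\ve a^T\ve B(\alpha)\ve a$ for $\mu=(\ve a,\ve b)$. The symmetry of $\ve B$ gives
\begin{equation}\label{eq:chirp}
\overline{G_{\alpha,\ve u}(\ve t)}\,(W_\mu G_{\alpha,\ve u})(\ve t)=\omega^{Q_\alpha(\mu)+\chi(\mu)},\qquad
\chi(\mu)=\ve t^T\big(\ve b-\ve B(\alpha)\ve a\big)+\ve u^T\ve a .
\end{equation}
For fixed $\alpha$, the map $(\ve t,\ve u)\mapsto\chi$ is a linear bijection onto the space of linear functionals on $V$. Thus each functional is measured by one sample $\ve t$ of the response to one chirp $\ve u$. The functionals with $\ve u=\ve 0$ are all measured by the same chirp. The next lemma shows that they are the derivatives at $\alpha$ of a polynomial that does not depend on $\alpha$.

Let $\ve p(X)$ be the vector of coefficients of $(Z-X)^{n-1}$, regarded as a polynomial in $Z$. For $\mu=(\ve a,\ve b)$ put
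\[
f_\mu(X)=\ve p(X)^T\big(\ve b-\ve B(X)\ve a\big)\in\F_q[X].
\]

\begin{lemma}\label{lem:jets}
The map $\mu\mapsto f_\mu$ is a linear bijection from $V$ onto the polynomials of degree less than $2n$. For $0\le i<n$,
\begin{equation}\label{eq:jets}
f_\mu^{(i)}(X)=\ve p^{(i)}(X)^T\big(\ve b-\ve B(X)\ve a\big).
\end{equation}
\end{lemma}
\begin{proof}
With $\ve x=(1,X,\dots,X^{n-1})^T$ we have $\ve B'=\ve x\ve x^T$. The product $(\ve p^{(i)})^T\ve x$ is the value of $\partial_X^i(Z-X)^{n-1}$ at $Z=X$. It vanishes for $i<n-1$ and equals $(-1)^{n-1}(n-1)!$ for $i=n-1$. Induction gives \eqref{eq:jets}, and one more differentiation gives
\[
f_\mu^{(n)}=(-1)^n(n-1)!\,\ve x^T\ve a .
\]
Hence $f_\mu=0$ forces $\ve a=\ve 0$, and then $\ve b=\ve 0$ because the entries of $\ve p$ are nonzero monomials of distinct degrees. The $i$th entries of $\ve p$ and $\ve B\ve a$ have degrees at most $n-1-i$ and $n+i$, so $\deg f_\mu<2n$. A comparison of dimensions completes the proof.
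\end{proof}

Let $r$ be the least integer in $\{1,\dots,2n-1\}$ with
\begin{equation}\label{eq:r}
(q/\Lambda^4)^{r+1}\ge qK/\eta ,
\end{equation}
and let $r=2n$ if there is none. This choice and $K\le L^2\le q^{2n}$ imply
\begin{equation}\label{eq:size}
K\le q^{r+1}\le Kq^2\Lambda^{8n+3}.
\end{equation}
For each $\alpha\in\F_q$, define the surjective linear map
\[
h_\alpha\colon V\to\F_q^r,\qquad h_\alpha(\mu)=\big(f_\mu(\alpha),f_\mu'(\alpha),\dots,f_\mu^{(r-1)}(\alpha)\big)^T .
\]
We call its fibers \emph{buckets}. The next two lemmas, due in essence to \cite{KT} and \cite{BGIKS}, are proven in Appendices~\ref{app:exp} and~\ref{app:rest}.

\begin{lemma}\label{lem:exp}
Every $\mathcal S\subseteq V$ with $|\mathcal S|\le K/\eta$ satisfies
\[
\big|\{(\alpha,h_\alpha(\mu)):\alpha\in\F_q,\ \mu\in\mathcal S\}\big|\ge(1-\eta)q|\mathcal S| .
\]
\end{lemma}

For a vector $\ve v$ indexed by $V$, let $\rest_\alpha(\ve v,\beta)$ be the sum of the moduli of its entries in the bucket $h_\alpha^{-1}(\beta)$, with one largest entry omitted.

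\begin{lemma}\label{lem:rest}
For every $\ve v$ and all sets $T_\alpha\subseteq\F_q^r$ with $|T_\alpha|\le K$,
\[
\frac1q\sum_{\alpha\in\F_q}\sum_{\beta\in T_\alpha}\rest_\alpha(\ve v,\beta)\le4\eta\nrm{\ve v}_1 .
\]
\end{lemma}

\subsection{The probing signal}\label{sec:signal}

Let $\mu_1,\dots,\mu_{2n}$ be the coordinates of $\mu\in V$. Let $\mathcal E$ consist of the zero functional and the functionals
\[
\chi_{i,\ell}(\mu)=2^\ell\mu_i,\qquad 1\le i\le2n,\quad 0\le\ell<\log_2q .
\]
Then $|\mathcal E|\le\Lambda$. The nonzero functionals are needed only in Section~\ref{sec:alg}. Our aim is to measure the bucket sums
\[
\Sigma_{\alpha,\chi}(\ve v,\beta)=\sum_{\mu:\,h_\alpha(\mu)=\beta}v_\mu\,\omega^{Q_\alpha(\mu)+\chi(\mu)},\qquad\alpha\in\F_q,\ \chi\in\mathcal E,\ \beta\in\F_q^r,
\]
of the vector $\ve v=\Psi\ve s$.

For each triple $(\alpha,\chi,\xi)\in\F_q\times\mathcal E\times\F_q^r$, let $(\ve t,\ve u)$ be the pair that corresponds in \eqref{eq:chirp} to the functional $\chi+\xi^Th_\alpha$. By \eqref{eq:jets}, $\ve u$ does not depend on the first $\min(r,n)$ coordinates of $\xi$. The number of distinct pairs $(\alpha,\ve u)$ that occur is therefore
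\begin{equation}\label{eq:frames}
N_0\le q\Lambda\max(1,q^{r-n})\le q\Lambda\,(1+q^r/L).
\end{equation}

For each of these pairs, form the \emph{frame} consisting of two periods of
\[
g_{\alpha,\ve u}=\Lambda^{-1}\mathcal PG_{\alpha,\ve u}\in\C^L .
\]
The probing signal $c$ is the concatenation of the $N_0$ frames, starting at time zero. By \eqref{eq:fiber}, $|c[t]|\le1$. During the second half of a frame, the response \eqref{eq:model} equals the periodic response $Hg_{\alpha,\ve u}$.

For each triple with $\varphi(\ve t)\ne0$, we include in $\Omega$ the instant at position $\kappa(\ve t)$ in the second half of the frame $(\alpha,\ve u)$. Then $|\Omega|\le\Lambda q^{r+1}$, and $c$ has length $2LN_0$. Part i) of Theorem~\ref{th:design} and the bound on the construction time follow from \eqref{eq:size} and \eqref{eq:frames}. Note that $\Omega$, and the values of $c$ on $\Omega$, can be computed in time $K\Xi$.

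\begin{lemma}\label{lem:meas}
There are linear functions $Y_{\alpha,\chi}(\ve y,\beta)$ of $\ve y$, jointly computable in time $K\Xi$, such that
\[
Y_{\alpha,\chi}(\ve A\ve s,\beta)=\Sigma_{\alpha,\chi}(\Psi\ve s,\beta).
\]
For every $\ve y$ and all sets $T_\alpha$ with $|T_\alpha|\le K$, they satisfy
\begin{equation}\label{eq:energy}
\frac1q\sum_\alpha\sum_{\beta\in T_\alpha}\max_{\chi\in\mathcal E}|Y_{\alpha,\chi}(\ve y,\beta)|\le\Lambda^2\nrm{\ve y}_2 .
\end{equation}
\end{lemma}
\begin{proof}
For each triple, let $D(\alpha,\chi,\xi)$ be the corresponding entry of $\ve y$ multiplied by $\Lambda\varphi(\ve t)\overline{G_{\alpha,\ve u}(\ve t)}$. Put $D(\alpha,\chi,\xi)=0$ if $\varphi(\ve t)=0$. For $\ve y=\ve A\ve s$, equations \eqref{eq:PR}, \eqref{eq:lift}, and \eqref{eq:chirp} give, in both cases,
\[
D(\alpha,\chi,\xi)=\overline{G_{\alpha,\ve u}(\ve t)}\,(\mathcal RH\mathcal PG_{\alpha,\ve u})(\ve t)=\sum_\mu(\Psi\ve s)_\mu\,\omega^{Q_\alpha(\mu)+\chi(\mu)+\xi^Th_\alpha(\mu)}.
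\]
We therefore take
\[
Y_{\alpha,\chi}(\ve y,\beta)=q^{-r}\sum_\xi D(\alpha,\chi,\xi)\,\omega^{-\xi^T\beta}.
\]
For each $(\alpha,\chi)$, this transform can be computed one coordinate at a time in $O(rq^{r+1})$ operations.

For fixed $(\alpha,\chi)$, distinct $\xi$ give distinct pairs $(\ve t,\ve u)$, because $h_\alpha$ is onto. By \eqref{eq:fiber}, each entry of $\ve y$ is thus used by at most $\Lambda|\mathcal E|\le\Lambda^2$ triples. Parseval's identity gives
\[
\sum_{\alpha,\chi,\beta}|Y_{\alpha,\chi}(\ve y,\beta)|^2\le q^{-r}\Lambda^4\nrm{\ve y}_2^2 .
\]
By the Cauchy--Schwarz inequality, the left side of \eqref{eq:energy} is at most $\Lambda^2(K/q^{r+1})^{1/2}\nrm{\ve y}_2$. Now use \eqref{eq:size}.
\end{proof}

\subsection{Robustness}

Lemmas~\ref{lem:lift}, \ref{lem:rest}, and \ref{lem:meas} involve only linear identities with scalar coefficients, the triangle inequality, and Parseval's identity. Their identities and inequalities therefore hold for vectors with entries in a Hilbert space.

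Let $\ve s$ be such a vector, let $\Gamma$ index its $K$ largest entries, and put $\ve v=\Psi\ve s$. By Lemma~\ref{lem:lift},
\[
\nrm{\ve v}_1\le2\Lambda\nrm{\ve s}_1,\qquad
\nrm{\ve s}_{(K)}\le\Lambda\sum_{\lambda\in\Gamma}|v_{\mu(\lambda)}|+\Lambda\delta\nrm{\ve s}_1 .
\]
The $\ell_1$-norm of $\ve v$ on a bucket is at most $|\Sigma_{\alpha,0}(\ve v,\beta)|+2\rest_\alpha(\ve v,\beta)$. Sum this over $\beta\in T_\alpha=h_\alpha(\mu(\Gamma))$ and average over $\alpha$. Lemmas~\ref{lem:rest} and~\ref{lem:meas} give
\[
\sum_{\lambda\in\Gamma}|v_{\mu(\lambda)}|\le\Lambda^2\nrm{\ve A\ve s}_2+8\eta\nrm{\ve v}_1 .
\]
Hence
\begin{equation}\label{eq:final}
\nrm{\ve s}_{(K)}\le\big(16/\Lambda+\Lambda\delta\big)\nrm{\ve s}_1+\Lambda^3\nrm{\ve A\ve s}_2 .
\end{equation}
The coefficient of $\nrm{\ve s}_1$ tends to zero as $L\to\infty$. This completes the proof of Theorem~\ref{th:design}.\qed

\section{Recovering the spreading function}\label{sec:alg}

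The algorithm of Theorem~\ref{th:alg} first computes all $Y_{\alpha,\chi}(\ve y,\beta)$ and sets $\hat{\ve s}=\ve 0$. It then repeats the following steps $\lceil11\log_2L\rceil$ times. All vectors are stored as lists of their nonzero entries.

\begin{enumerate}
\setlength\itemindent{0.8cm}
\item[Step 1)] For all $\alpha,\chi,\beta$, compute
\[
Z_{\alpha,\chi}(\beta)=Y_{\alpha,\chi}(\ve y,\beta)-\Sigma_{\alpha,\chi}(\Psi_0\hat{\ve s},\beta).
\]
\item[Step 2)] For each $\alpha$, start from the zero vector $\ve z^\alpha$ indexed by $V$. For each $\beta$ such that no $Z_{\alpha,\chi}(\beta)$ vanishes, search, one coordinate at a time, for a $\mu\in V$ with
\begin{equation}\label{eq:test}
\Big\lVert\frac1{2\pi}\arg\frac{Z_{\alpha,\chi_{i,\ell}}(\beta)}{Z_{\alpha,0}(\beta)}-\frac{2^\ell\mu_i}q\Big\rVert_{\mathbb T}<\frac18\qquad\text{for all }i,\ell .
\end{equation}
If there is one and $h_\alpha(\mu)=\beta$, set $z^\alpha_\mu=\omega^{-Q_\alpha(\mu)}Z_{\alpha,0}(\beta)$.
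\item[Step 3)] Put $\ve z=q^{-1}\sum_\alpha\ve z^\alpha$ and $\tilde s_\lambda=\hat s_\lambda+z_{\mu(\lambda)}/\psi_\lambda$. Replace $\hat{\ve s}$ by the vector that keeps only the $K$ largest entries of $\tilde{\ve s}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:alg}]
At most one $\mu$ satisfies \eqref{eq:test}. Indeed, if $\mu_i\ne\mu_i'$, repeated doubling gives an $\ell<\log_2q$ with $\dst{2^\ell(\mu_i-\mu_i')/q}\ge1/4$. The vectors $\Psi_0\hat{\ve s}$ and $\ve z$ have at most $K\Lambda$ and $q^{r+1}$ nonzero entries, respectively. The running time now follows from \eqref{eq:size} and Lemmas~\ref{lem:lift} and~\ref{lem:meas}.

Consider one round, and put $E=\nrm{\ve s-\hat{\ve s}}_1$ and $\ve v=\Psi_0(\ve s-\hat{\ve s})$. Then $\nrm{\ve v}_1\le\Lambda E$. The numbers $Z_{\alpha,\chi}(\beta)$ differ from $\Sigma_{\alpha,\chi}(\ve v,\beta)$ by at most
\[
\epsilon_\alpha(\beta)=\max_{\chi\in\mathcal E}\big|\Sigma_{\alpha,\chi}(\Psi_1\ve s,\beta)+Y_{\alpha,\chi}(\ve w,\beta)\big| .
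\]
Fix a bucket, let $v_{\mu^*}$ be its largest entry, and put $\rho=\rest_\alpha(\ve v,\beta)+\epsilon_\alpha(\beta)$. We claim that $\ve v-\ve z^\alpha$ has $\ell_1$-norm at most $10\rho$ on this bucket.

Suppose that $|v_{\mu^*}|>4\rho$. Then the argument of each $Z_{\alpha,\chi}(\beta)$ is within $\arcsin(1/4)$ of that of $v_{\mu^*}\omega^{Q_\alpha(\mu^*)+\chi(\mu^*)}$. Since $\arcsin(1/4)/\pi<1/8$, Step 2 finds $\mu^*$, and the error on the bucket is at most $2\rho$. If instead $|v_{\mu^*}|\le4\rho$, then $\ve v$ and $\ve z^\alpha$ each have $\ell_1$-norm at most $5\rho$ on the bucket. This proves the claim.

For each $\alpha$, any $K$ indices lie in at most $K$ buckets. Averaging the claim over $\alpha$, and using Lemma~\ref{lem:rest}, Lemma~\ref{lem:lift} ii), and \eqref{eq:energy}, we obtain
\[
\nrm{\ve v-\ve z}_{(K)}\le10\big(4\eta\Lambda E+\delta\nrm{\ve s}_1+\Lambda^2\nrm{\ve w}_2\big).
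\]
By Lemma~\ref{lem:lift} iii), $s_\lambda-\tilde s_\lambda=(v_{\mu(\lambda)}-z_{\mu(\lambda)})/\psi_\lambda$. Hence $\nrm{\ve s-\tilde{\ve s}}_{(K)}\le\Lambda\nrm{\ve v-\ve z}_{(K)}$.

Let $\Gamma$ index the $K$ largest entries of $\tilde{\ve s}$. Then $\nrm{\ve s_\Gamma}_1\ge\nrm{\ve s}_{(K)}-2\nrm{\ve s-\tilde{\ve s}}_{(K)}$. The error after the round is therefore at most
\[
\sigma_K(\ve s)+3\nrm{\ve s-\tilde{\ve s}}_{(K)}\le\sigma_K(\ve s)+\frac{120}\Lambda E+30\Lambda\delta\nrm{\ve s}_1+30\Lambda^3\nrm{\ve w}_2 .
\]
For large $L$ we have $120/\Lambda\le1/2$. The initial error is $\nrm{\ve s}_1$, so the final error is at most
\begin{equation}\label{eq:algfinal}
2\sigma_K(\ve s)+60\Lambda^3\nrm{\ve w}_2+\big(L^{-11}+60\Lambda\delta\big)\nrm{\ve s}_1 .
\end{equation}
This implies \eqref{eq:alg}.
\end{proof}

\section{Fourier sampling and compressive identification}\label{sec:comp}

\subsection{Explicit partial Fourier matrices}

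\begin{proof}[Proof of Theorem~\ref{th:dft}]
Let $\Omega_0$ be the reduction of $\Omega$ modulo $L$. Regard a vector $\ve s$ of length $L$ as a spreading function supported on the delay $k=0$. Then
\[
(\ve A\ve s)_t=c[t]\,(\ve F^{\Omega_0}\ve s)_{t\bmod L},\qquad t\in\Omega .
\]
Thus $\ve A\ve s=\ve C\ve F^{\Omega_0}\ve s$ for a matrix $\ve C$ with at most one nonzero entry per row, which can be computed in time $K\Xi$. Each residue modulo $L$ is sampled at most once per frame, so $\ve C$ has operator norm at most $\sqrt{N_0}$. For $K\le L$, \eqref{eq:size} and \eqref{eq:frames} bound $N_0$ by a fixed power of $q\Lambda^n$. Robustness now follows from \eqref{eq:final}.

For the second statement, apply the algorithm of Section~\ref{sec:alg} to $\ve C(\ve F^{\Omega_0}\ve s+\ve w)$, discard the output entries with $k\ne0$, and use \eqref{eq:algfinal}.
\end{proof}

\subsection{Continuous-time underspread systems}

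Let $H$ now be an operator on signals of a real variable,
\[
(Hx)(t)=\iint s_H(\tau,\nu)\,x(t-\tau)\,e(\nu t)\,d\nu\,d\tau .
\]
Assume that $s_H$ is square-integrable and supported in $[0,L_1T)\times[0,L_2/(TL))$, where $L_1,L_2$ are positive integers with $L_1L_2\le L$. This rectangle has area at most one. It consists of $L_1L_2$ translates of the cell $U=[0,T)\times[0,1/(TL))$, which has area $1/L$. The content of the cell $(k,m)$ is the element
\[
s_{k,m}(t,f)=s_H\Big(t+kT,\,f+\frac m{TL}\Big)\,e\Big(\Big(f+\frac m{TL}\Big)t\Big)
\]
of $L^2(U)$.

We use the following identity from \cite[Sec.~4.2]{HB}. Probe $H$ with $\sum_kc_k\delta(t+kT)$, where $\delta(\cdot)$ is the Dirac impulse and $(c_k)$ has period $L$. From the response $y$, form
\[
z_p(t,f)=TL\,e(-pTf)\sum_{i\in\Z}y(t+pT-iTL)\,e(iTLf),\qquad(t,f)\in U .
\]
Then
\begin{equation}\label{eq:zak}
z_p=\sum_{k,m}c_{k-p}\,e(pm/L)\,s_{k,m},\qquad p=0,\dots,L-1 .
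\end{equation}
The function $z_p$ depends only on the restriction of $y$ to $\mathcal T_p=[pT,(p+1)T)+TL\Z$, and $\nrm{z_p}_{L^2(U)}^2=TL\,\nrm{y}_{L^2(\mathcal T_p)}^2$.

\begin{corollary}\label{cor:cont}
Let $1\le K\le L$ and $\Delta=K/L$. Take $c_k=e\big(L_2k(k+L)/(2L)\big)$, and observe the response only on $\mathcal T=\bigcup_{p\in\Omega_0}\mathcal T_p$, with $\Omega_0$ as in Theorem~\ref{th:dft}. This is a fraction at most $\Delta\Xi$ of the time axis. If the observation is corrupted by noise $w$ with $\sqrt{TL}\,\nrm{w}_{L^2(\mathcal T)}\le\epsilon$, then \textup{(P1)}, applied to the equations \eqref{eq:zak} with $p\in\Omega_0$, returns an estimate with
\[
\sum_{k,m}\nrm{\hat s_{k,m}-s_{k,m}}_{L^2(U)}\le4\sigma_K(\ve s)+8\Xi\epsilon .
\]
In particular, in the absence of noise, every operator whose active cells have total area at most $\Delta$ is recovered exactly, without knowledge of their positions.
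\end{corollary}
\begin{proof}
The sequence $(c_k)$ is unimodular, has period $L$, and satisfies $c_{k-p}=c_kc_{-p}\,e(-L_2kp/L)$. Hence \eqref{eq:zak} becomes
\[
\overline{c_{-p}}\,z_p=\sum_{k,m}c_ks_{k,m}\,e\big(p(m-L_2k)/L\big).
\]
The integers $m-L_2k$ with $0\le k<L_1$ and $0\le m<L_2$ are distinct modulo $L$. Up to unimodular factors in the rows and columns, the system matrix therefore consists of distinct columns of $\ve F^{\Omega_0}$. It is robust by Theorem~\ref{th:dft}, and Lemma~\ref{lem:bp} applies with the Hilbert space $L^2(U)$.
\end{proof}

Here (P1) is a finite-dimensional convex program. Projecting every $\hat s_{k,m}$ onto the span of the $|\Omega_0|$ observed functions increases neither the objective nor the residual.

Finally, the system matrix of multi-coset sampling is also a partial DFT matrix acting on function-valued unknowns \cite{FB}. The sets $\Omega_0$ are therefore explicit patterns for robust spectrum-blind sampling by convex optimization, at a rate within the factor $\Xi$ of the total width of the $K$ occupied spectral cells.

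\appendix

\section{Proof of Lemma~\ref{lem:exp}}\label{app:exp}

The argument is that of Kalev and Ta-Shma \cite{KT}. If $r=2n$, every $h_\alpha$ is injective and there is nothing to prove. Let $r<2n$ and put $d=\lfloor\eta q/(2n)\rfloor$. Then $d/(r+1)\ge\eta q/(8n^2)\ge q/\Lambda^4$. By \eqref{eq:r}, the number of monomials of degree at most $d$ in $r+1$ variables is
\[
\binom{d+r+1}{r+1}>\Big(\frac d{r+1}\Big)^{r+1}\ge q|\mathcal S| .
\]
Hence some nonzero $P_0\in\F_q[X,Y_0,\dots,Y_{r-1}]$ of degree at most $d$ vanishes at all points $(\alpha,h_\alpha(\mu))$ with $\mu\in\mathcal S$.

As long as $P_i$ involves some $Y_\nu$, let $P_{i+1}=\partial P_i/\partial Y_\nu$ for the largest such $\nu$. Since $d<q$, all $P_i$ are nonzero. The sequence ends with a nonzero polynomial in $X$ alone.

Write $P[f]=P(X,f,\dots,f^{(r-1)})$. The polynomials $P_i[f_\mu]$ have degree less than $2nd\le\eta q$. For $\mu\in\mathcal S$, the polynomial $P_0[f_\mu]$ has $q$ roots and is therefore zero. Let $i(\mu)\ge1$ be the first index $i$ with $P_i[f_\mu]\ne0$. Call $\alpha$ \emph{good} for $\mu$ if $P_{i(\mu)}[f_\mu](\alpha)\ne0$. Each $\mu\in\mathcal S$ has at least $(1-\eta)q$ good values. It suffices to show that a point $(\alpha,h_\alpha(\mu))$ with $\alpha$ good for $\mu$ determines $\mu$.

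The point determines $i=i(\mu)$, as the first index for which $P_i$ does not vanish there. Let $Y_\nu$ be the highest variable in $P_{i-1}$. Differentiating the identity $P_{i-1}[f_\mu]=0$ exactly $\ell\ge1$ times gives
\[
P_i[f_\mu]\,f_\mu^{(\nu+\ell)}+\tilde P_\ell\big(X,f_\mu,\dots,f_\mu^{(\nu+\ell-1)}\big)=0,
\]
where the polynomial $\tilde P_\ell$ depends only on $P_{i-1}$ and $\ell$. Since $P_i[f_\mu](\alpha)\ne0$, the point determines all derivatives of $f_\mu$ at $\alpha$, one after the other. As $\deg f_\mu<q$, it determines $f_\mu$, and hence $\mu$.\qed

\section{Proof of Lemma~\ref{lem:rest}}\label{app:rest}

Order $V$ so that the moduli $x_1\ge x_2\ge\cdots$ of the entries of $\ve v$ are nonincreasing, and put $x_{|V|+1}=0$. Let $N_i$ count the pairs $(\alpha,\mu)$ such that $\mu$ is among the first $i$ elements, $h_\alpha(\mu)\in T_\alpha$, and $\mu$ is not the first element of its bucket. Put $K'=K/\eta$, which is an integer.

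For $i\le K'$, Lemma~\ref{lem:exp} gives $N_i\le\eta qi$. For $i>K'$, split the first $i$ elements into $\lceil i/K'\rceil\le2i/K'$ blocks of size at most $K'$. Within one block, Lemma~\ref{lem:exp} shows that for at most $\eta qK'$ pairs $(\alpha,\mu)$, the element $\mu$ shares its bucket with an earlier element of the block. Among the remaining pairs, at most $qK=\eta qK'$ have $h_\alpha(\mu)\in T_\alpha$. Thus $N_i\le4\eta qi$ for all $i$. Summation by parts gives
\[
\sum_\alpha\sum_{\beta\in T_\alpha}\rest_\alpha(\ve v,\beta)=\sum_{i\ge1}N_i(x_i-x_{i+1})\le4\eta q\sum_{i\ge1}i(x_i-x_{i+1})=4\eta q\nrm{\ve v}_1 ,
\]
which is the claim.\qed

\begin{thebibliography}{99}
\small

\bibitem{Kai} T. Kailath, ``Measurements on time-variant communication channels,'' \emph{IRE Trans. Inf. Theory}, vol.~8, 1962.

\bibitem{Bel} P. A. Bello, ``Measurement of random time-variant linear channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~15, 1969.

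\bibitem{PW06} G. E. Pfander and D. F. Walnut, ``Measurement of time-variant linear channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{HB} R. Heckel and H. B\"olcskei, ``Identification of sparse linear operators,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, 2013; arXiv:1209.5187.

\bibitem{PW16} G. E. Pfander and D. F. Walnut, ``Sampling and reconstruction of operators,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, 2016; arXiv:1503.00628.

\bibitem{HS} M. A. Herman and T. Strohmer, ``High-resolution radar via compressed sensing,'' \emph{IEEE Trans. Signal Process.}, vol.~57, 2009.

\bibitem{PRT} G. E. Pfander, H. Rauhut, and J. Tanner, ``Identification of matrices having a sparse representation,'' \emph{IEEE Trans. Signal Process.}, vol.~56, 2008.

\bibitem{KMR} F. Krahmer, S. Mendelson, and H. Rauhut, ``Suprema of chaos processes and the restricted isometry property,'' \emph{Comm. Pure Appl. Math.}, vol.~67, 2014.

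\bibitem{Mal} R.-D. Malikiosis, ``A note on Gabor frames in finite dimensions,'' \emph{Appl. Comput. Harmon. Anal.}, vol.~38, 2015.

\bibitem{LPW} J. Lawrence, G. E. Pfander, and D. Walnut, ``Linear independence of Gabor systems in finite dimensional vector spaces,'' \emph{J. Fourier Anal. Appl.}, vol.~11, 2005.

\bibitem{Moi} A. Moitra, ``Super-resolution, extremal functions and the condition number of Vandermonde matrices,'' in \emph{Proc. STOC}, 2015.

\bibitem{BDFKK} J. Bourgain, S. Dilworth, K. Ford, S. Konyagin, and D. Kutzarova, ``Explicit constructions of RIP matrices and related problems,'' \emph{Duke Math. J.}, vol.~159, 2011.

\bibitem{GUV} V. Guruswami, C. Umans, and S. Vadhan, ``Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes,'' \emph{J. ACM}, vol.~56, 2009.

\bibitem{BGIKS} R. Berinde, A. C. Gilbert, P. Indyk, H. Karloff, and M. J. Strauss, ``Combining geometry and combinatorics: A unified approach to sparse signal recovery,'' in \emph{Proc. Allerton Conf.}, 2008.

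\bibitem{Iwen} M. A. Iwen, ``Combinatorial sublinear-time Fourier algorithms,'' \emph{Found. Comput. Math.}, vol.~10, 2010.

\bibitem{MZIC} S. Merhi, R. Zhang, M. A. Iwen, and A. Christlieb, ``A new class of fully discrete sparse Fourier transforms: Faster stable implementations with guarantees,'' \emph{J. Fourier Anal. Appl.}, vol.~25, 2019.

\bibitem{LN} Y. Li and V. Nakos, ``Deterministic sparse Fourier transform with an $\ell_\infty$ guarantee,'' in \emph{Proc. ICALP}, 2020.

\bibitem{CI} M. Cheraghchi and P. Indyk, ``Nearly optimal deterministic algorithm for sparse Walsh--Hadamard transform,'' \emph{ACM Trans. Algorithms}, vol.~13, 2017.

\bibitem{KT} I. Kalev and A. Ta-Shma, ``Unbalanced expanders from multiplicity codes,'' in \emph{Proc. APPROX/RANDOM}, 2022.

\bibitem{Fish} A. Fish, S. Gurevich, R. Hadani, A. M. Sayeed, and O. Schwartz, ``Delay-Doppler channel estimation in almost linear complexity,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, 2013.

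\bibitem{Sot} F. Sottile, ``Frontiers of reality in Schubert calculus,'' \emph{Bull. Amer. Math. Soc.}, vol.~47, 2010.

\bibitem{DR} A. Dutt and V. Rokhlin, ``Fast Fourier transforms for nonequispaced data,'' \emph{SIAM J. Sci. Comput.}, vol.~14, 1993.

\bibitem{HvdH} D. Harvey and J. van der Hoeven, ``Integer multiplication in time $O(n\log n)$,'' \emph{Ann. of Math.}, vol.~193, 2021.

\bibitem{BIR} R. Berinde, P. Indyk, and M. Ru\v{z}i\'c, ``Practical near-optimal sparse recovery in the $L_1$ norm,'' in \emph{Proc. Allerton Conf.}, 2008.

\bibitem{HIKP} H. Hassanieh, P. Indyk, D. Katabi, and E. Price, ``Nearly optimal sparse Fourier transform,'' in \emph{Proc. STOC}, 2012.

\bibitem{FR} S. Foucart and H. Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.

\bibitem{FB} P. Feng and Y. Bresler, ``Spectrum-blind minimum-rate sampling and reconstruction of multiband signals,'' in \emph{Proc. ICASSP}, 1996.

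\end{thebibliography}
\end{document}
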